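\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[round]{natbib}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Linear Sobolev extension on weighted graphs under an excluded minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A function given on some vertices of a weighted graph has an extension of least $p$-energy, but for $p\neq 2$ this extension generally depends non-linearly on the data. We study how much is lost by insisting on a linear rule. For $1<p<\infty$ and every connected graph, the loss under the worst weights and the worst set of vertices is $(\log h)^{|1/p-1/2|+o(1)}$, where $h$ is the order of the largest complete minor. The upper bound is $C_p(\log h)^{|1/p-1/2|}$, whatever the size and the degrees of the graph. Hence, for $p\neq2$, a class of graphs admits uniformly bounded linear extension operators if and only if it excludes a minor. This extends recent results for trees. The proof rests on a property of reversible random walks on minor-free graphs: with constant probability, a vertex near the future path belongs to a list of polynomially many vertices computed from the past.
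\end{abstract}

\maketitle

\noindent{\it Keywords:} Sobolev extension, Lipschitz extension, Hadwiger number, reversible Markov chain, graph separators

\bigskip

Whether data can be extended linearly, with nearly optimal Sobolev norm, is a basic question in extension theory \citep{fil}. On a finite connected graph $G=(V,\mathcal E)$ with edge weights $w_{xy}>0$, the seminorm is
\[
\|f\|_w=\Big(\sum_{xy\in\mathcal E}w_{xy}|f(x)-f(y)|^p\Big)^{1/p}.
\]
A linear extension operator from a non-empty set $K\subset V$ is a linear map $\mathsf T:\mathbb R^K\to\mathbb R^V$ that leaves the values on $K$ unchanged. Let $\lambda_p(G)$ be the least $\lambda$ such that, for all $w$ and $K$, some such operator satisfies
\begin{equation}\label{eq:def}
\|\mathsf T(f|_K)\|_w\le\lambda\|f\|_w\qquad\text{for all }f\in\mathbb R^V.
\end{equation}
Harmonic extension gives $\lambda_2(G)=1$. For $p\ne2$, the problem is to find the feature of $G$ that governs $\lambda_p(G)$, and the rate at which it does so.

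We show that this feature is the Hadwiger number $h(G)$, the order of the largest complete minor of $G$. With $h=\max\{h(G),3\}$ and $\alpha=|1/p-1/2|$, Theorem \ref{thm:main} states that
\begin{equation}\label{eq:main}
c_p\Big(\frac{\log h}{\log\log h}\Big)^{\alpha}\le\lambda_p(G)\le C_p(\log h)^{\alpha}.
\end{equation}
Both bounds hold for each individual graph. For example, $\lambda_p$ stays bounded on the $n\times n$ grid, whereas on the $n\times n\times2$ grid it grows like $(\log n)^{\alpha+o(1)}$. Our main contribution is the upper bound. The lower bound adapts the linearization argument of \citet{jl}.

Earlier work on \eqref{eq:def} concerns trees. \citet{fk} built bounded operators on binary trees with radially symmetric weights, and conjectured that no uniform bound holds for general weights. \citet{ci} related this question to second-order Sobolev extension in the plane. Two recent preprints \citep{treeA,treeB} give bounded operators on weighted trees in general. We know of no earlier treatment of graphs with cycles and arbitrary weights for $1<p<\infty$, $p\neq2$.

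More is known at the endpoints. \citet{ln} extended Lipschitz functions using random partitions, and the case $p=1$ arises in vertex sparsification \citep{mm,egk}. Combining \citet{ln} with the optimal partitions of \citet{cf} and with Lemma \ref{lem:dual} below gives $\lambda_p(G)\le C\log h$. This already shows boundedness under an excluded minor, but its exponent is more than twice the correct one and does not decrease as $p\to2$. The exponent $\alpha$ is familiar from projections in $L_p$ \citep{lewis} and from extension of Hilbert-valued maps on finite subsets of $L_p$ \citep{mp}. Those results bound a dimension or a cardinality, and here neither is bounded.

Our approach replaces cardinality by conditional entropy. We attach to a random walk a label, which is a vertex near its path. The label may take arbitrarily many values, but it takes only $h^{O(1)}$ values given the distant past, and likewise given the distant future. Averaging the label over the paths through a vertex then gives a function with small gradient.

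Throughout, $1<p<\infty$, graphs are finite and simple, and $h\ge3$ is an integer. We write
\[
\beta=\log h,\qquad\alpha_1=(1/p-1/2)_+,\qquad\alpha_2=(1/2-1/p)_+,
\]
so that $\alpha=\alpha_1+\alpha_2$. The norm of $\ell_p^d$ is $\|\cdot\|$, and $\dist$ between vertices is the unweighted graph distance. A map on $V$ is $L$-Lipschitz if its increment along each edge has norm at most $L$. A \emph{random walk on $G$} is a stationary reversible Markov chain $(X_t)_{t\in\mathbb Z}$ that at each step stays put or crosses an edge. Its transition operator is $P$. The positive constants $c,C$ may change between occurrences and depend at most on $p$.

\section{Linear extension as a Lipschitz problem}

\subsection{Vector-valued formulation}

A linear operator must extend many functions at once, and must respect the linear relations that they satisfy on $K$. Lemma \ref{lem:dual} says that this is the only obstruction. It is a separation argument of the kind used by \citet{ball} and \citet{mm}, see Section \ref{sec:dual}.

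\begin{lemma}\label{lem:dual}
Let $G$ be connected. Then $\lambda_p(G)\le\lambda$ if and only if, for all $d$, all $F:V\to\ell_p^d$ and all non-empty $K\subset V$, there is $\widetilde F:V\to\operatorname{span}F(K)$ that equals $F$ on $K$ and satisfies
\begin{equation}\label{eq:edge}
\|\widetilde F(x)-\widetilde F(y)\|\le\lambda\|F(x)-F(y)\|\qquad\text{for all }xy\in\mathcal E.
\end{equation}
\end{lemma}

\subsection{Reduction to one scale}

After subdividing edges, one may take $F$ to be $1$-Lipschitz. We split the graph into dyadic layers according to the distance from $K$. On each layer $F$ is close to the subspace $Z=\operatorname{span}F(K)$, and it has to be moved into $Z$.

\begin{prop}\label{prop:scale}
Let $G$ have no $K_{h+1}$ minor, let $Z\subset\ell_p^d$ be a linear subspace, and let $R>0$. Suppose that $F:V\to\ell_p^d$ is $1$-Lipschitz and that each $F(x)$ is within distance $R$ of $Z$. Then there is a $C\beta^\alpha$-Lipschitz map $F_R:V\to Z$ with $\|F_R(x)-F(x)\|\le CR$ for all $x$.
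\end{prop}

\section{Smoothing along random walks}

\subsection{Partial averages}

Following \citet{ball}, we use duality to replace bounds on every edge by bounds on average over one step of an arbitrary random walk. Our label exists only with constant probability, so we also keep track of its mass $m(x)$ at each vertex. Duality turns a lower bound on the mean of $m$ into a pointwise lower bound, after which one can divide by $m$.

\subsection{Two-sided conditioning}

Fix an integer $T\ge1$ and let
\[
\mathcal F_s=\sigma(X_{-T},\dots,X_s),\qquad\mathcal G_s=\sigma(X_s,\dots,X_{2T}).
\]
For a function $W$ of the path $X_{-T},\dots,X_{2T}$, put
\[
d_sW=E(W\mid\mathcal F_{s+1})-E(W\mid\mathcal F_s),\qquad
d'_sW=E(W\mid\mathcal G_s)-E(W\mid\mathcal G_{s+1}).
\]
By the Markov property, their conditional means given $(X_s,X_{s+1})$ are $E(W\mid X_s,X_{s+1})-E(W\mid X_s)$ and $E(W\mid X_s,X_{s+1})-E(W\mid X_{s+1})$. Therefore
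\begin{equation}\label{eq:two}
E(W\mid X_{s+1})-E(W\mid X_s)=E(d_sW-d'_sW\mid X_s,X_{s+1}).
\end{equation}
Thus the gradient of $x\mapsto T^{-1}\sum_{0\le s<T}E(W\mid X_s=x)$ is controlled by the quadratic variations of two martingales. In $\ell_p$ these are small if $W$ takes few values given $\mathcal F_0$ and few values given $\mathcal G_T$. The endpoint of the walk need not have this property, even on a tree, because degrees are unbounded.

\section{Main results}

\subsection{Labels shared by the past and the future}

Theorem \ref{thm:label} supplies the label. Its list sizes depend only on $h$, and not on the graph, the transition probabilities or the length of the gap between past and future. On a rooted tree, one may think of the label as the highest vertex visited in the past, which the walk has a fair chance of visiting again.

\begin{thm}\label{thm:label}
There are integers $n\le N\le Ch^7$, depending only on $h$, with the following property. Let $G$ be connected with no $K_{h+1}$ minor, and let $(X_t)$ be a random walk on $G$. Let $\tau\ge1$ be an integer, $T=n\tau$ and $R\ge\sqrt T$. Then there are random sets $A$ and $A_t$, for $t=T,T+\tau,\dots,2T-\tau$, each with at most $N$ vertices, such that
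\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item $A$ is determined by $X_{-T},\dots,X_0$;
\item $A_t$ is determined by $(X_t,X_{t+\tau})$ and lies within distance $2R$ of $X_t$;
\item $\pr(A\cap\bigcup_tA_t\ne\emptyset)\ge1/32$.
\end{enumerate}
\end{thm}

\subsection{Extension constants}

A label from these lists has conditional entropy $O(\beta)$. For $p>2$ this costs a factor $\beta^{\alpha_2}$ in the gradient. For $p<2$ it shows that $F(X_t)$ stays within $C\beta^{\alpha_1}\sqrt T$ of the image of the label with constant probability. These are the two sources of the exponent in Part (i).

\begin{thm}\label{thm:main}
Let $G$ be connected with at least one edge, and let $h=\max\{h(G),3\}$.
\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item Upper bound. $\lambda_p(G)\le C(\log h)^\alpha$.
\item Lower bound. $\lambda_p(G)\ge c(\log h/\log\log h)^\alpha$.
\end{enumerate}
In particular, for $p\ne2$, $\lambda_p$ is bounded on a class of connected graphs if and only if the class excludes some minor.
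\end{thm}

\section{Examples}

Planar graphs have $h(G)\le4$, so they admit linear extension operators whose norm depends only on $p$. Graphs of genus $g$ have $h(G)\le C\sqrt{g+1}$, and graphs of treewidth $t$ have $h(G)\le t+1$. This gives the bounds $C\log^\alpha(g+2)$ and $C\log^\alpha(t+2)$. Complete graphs show that the exponent is optimal in both cases.

In the $n\times n\times2$ grid, join row $i$ of the first layer to column $i$ of the second. The resulting $n$ sets are connected and pairwise adjacent, so $n\le h(G)\le2n^2$. This gives the rate stated after \eqref{eq:main}.

Part (i) also covers norms with an additional term $\sum_x\mu_x|f(x)|^p$, where $\mu_x\ge0$. Add to $K$ a new vertex carrying the value $0$, joined to $x$ with weight $\mu_x$ whenever $\mu_x>0$. The Hadwiger number increases by at most one.

\section{Discussion}

Theorem \ref{thm:main} determines the exponent of $\log h$ for every graph and every $1<p<\infty$. It leaves a factor $(\log\log h)^\alpha$ between the bounds, and we do not know whether Part (i) can be improved by that factor. Our constants deteriorate as $p\to1$ or $p\to\infty$, so we obtain nothing new at the endpoints. The operators come from separation arguments, and an explicit formula would be of interest even for planar graphs.

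\section*{Supplementary material}

The remaining sections give the proofs. Besides textbook facts, we use the following published results. In (R1) and (R2), the graph has no $K_{h+1}$ minor.

\begin{enumerate}[leftmargin=*,label=(R\arabic*)]
\item For every $R>0$ there is a random partition of the vertices into sets of diameter at most $R$, measured in the whole graph, such that the ball of radius $r$ about any given vertex leaves the part of that vertex with probability at most $C_0\beta r/R$. Here $C_0$ is absolute \citep[Theorem 1]{cf}.
\item If the graph has $k$ vertices, then its treewidth is at most $(h+1)^{3/2}\sqrt k$ \citep{ast}, and it has at most $Ckh\sqrt{\log h}$ edges \citep{kos,tho}.
\item A martingale in $\ell_q^d$, $q\ge2$, that starts at $0$ and has increments of norm at most $1$ satisfies $\pr(\max_{s\le t}\|M_s\|_q\ge u\sqrt t)\le2\exp\{-u^2/(2q-2)\}$ \citep{pin}.
\item For $1<p\le2$, martingales in $\ell_p^d$ satisfy $\sum_{s<t}E\|M_{s+1}-M_s\|^2\le CE\|M_t\|^2$ \citep{pis}.
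\item For $p\le2$, the kernel $\exp(-\|a-b\|^p)$ is positive definite on $\ell_p^d$ \citep{sch}.
\end{enumerate}

\section{Proof of Lemma \ref{lem:dual}}\label{sec:dual}

Suppose that $\lambda_p(G)\le\lambda$, and fix $F$ and $K$. Let $\mathcal S$ be the set of $a\in\mathbb R^{\mathcal E}$ for which some extension $\widetilde F:V\to\operatorname{span}F(K)$ of $F|_K$ satisfies
\[
a_{xy}\ge\|\widetilde F(x)-\widetilde F(y)\|^p-\lambda^p\|F(x)-F(y)\|^p\qquad\text{for all }xy\in\mathcal E.
\]
This set is convex, upward closed and bounded below. It is closed because $G$ is connected and $\widetilde F$ is fixed on $K$. If $0\notin\mathcal S$, there is $w\ge0$ with $\inf_{a\in\mathcal S}\langle w,a\rangle>0$. Since $\mathcal S$ is bounded below, we may take $w$ strictly positive. Applying the operator in \eqref{eq:def} to each coordinate of $F$ gives $a\in\mathcal S$ with $\langle w,a\rangle\le0$, a contradiction. So $0\in\mathcal S$, which is \eqref{eq:edge}.

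For the converse, fix $w$, $K$ and $o\in K$. It suffices to define $\mathsf T$ on functions vanishing at $o$, where $\|\cdot\|_w$ is a norm, and to extend constants by constants. By compactness, it suffices to obtain \eqref{eq:def} with any $\lambda'>\lambda$ for finitely many functions $f_1,\dots,f_d$ of norm one. If this is impossible, separation gives a probability vector $(a_i)$ such that
\[
\sum_ia_i\|\mathsf T(f_i|_K)\|_w^p\ge(\lambda')^p
\]
for every linear extension operator $\mathsf T$. Apply \eqref{eq:edge} to $F=(a_i^{1/p}f_i)_i$. For $x\notin K$, write $\widetilde F(x)=\sum_{k\in K}t_{xk}F(k)$. The coefficients $t_{xk}$ define an extension operator for which the left-hand side equals $\sum w_{xy}\|\widetilde F(x)-\widetilde F(y)\|^p\le\lambda^p$, a contradiction. \qed

\section{Auxiliary results for Theorem \ref{thm:label}}

Lemma \ref{lem:move} is a known consequence of the forward--backward decomposition of \citet{lz}, as used by \citet{npss}. Lemma \ref{lem:div} is a weighted form of the recursive division of \citet{fre}. Lemma \ref{lem:list} builds the lists. Its notion of reaching a vertex through vertices of low rank comes from generalized colouring numbers \citep{ky}.

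For any function $f$ on $V$ and $s\le t$, telescoping gives
\begin{multline}\label{eq:lz}
(f+Pf)(X_t)-(f+Pf)(X_s)\\
=\sum_{j=s}^{t-1}\{f(X_{j+1})-Pf(X_j)\}-\sum_{j=s}^{t-1}\{f(X_j)-Pf(X_{j+1})\}.
\end{multline}
The terms of the first sum are martingale differences. By reversibility, so are those of the second when read backwards in time.

\begin{lemma}\label{lem:move}
Let $q\ge2$ and let $f:V\to\ell_q^d$ be $1$-Lipschitz. For any random walk, $t\ge1$ and $u>0$,
\[
\pr\Big(\max_{0\le s\le t}\|f(X_s)-f(X_0)\|_q\ge u\sqrt t\Big)\le Ce^{-cu^2/q},
\]
with absolute constants.
\end{lemma}

\begin{proof}
We have $\|f-Pf\|_q\le1$, and each term in \eqref{eq:lz} has norm at most $2$. Let $M^*$ and $M^{**}$ be the maximal norms of the forward and backward martingales on $[0,t]$. Then $2\|f(X_s)-f(X_0)\|_q\le2+M^*+2M^{**}$, and (R3) applies.
\end{proof}

\begin{lemma}\label{lem:div}
Let $H$ have no $K_{h+1}$ minor, let $\omega:V(H)\to[0,1]$ be vertex weights, and let $0<\epsilon\le1$. There is a vertex set $B$ with $\omega(B)\le\epsilon\,\omega(V(H))$ such that every component of $H-B$, together with its neighbours in $B$, has weight at most $Ch^6/\epsilon^2$.
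\end{lemma}

\begin{proof}
We first show that, if the total weight is $W\ge1$, then some set of weight at most $\kappa\sqrt W$, with $\kappa=Ch^3$, leaves components of weight at most $W/2$.

Repeatedly contract an edge whose ends have total weight at most $1$, adding their weights. In the resulting minor $H_1$, fewer than $2W$ vertices have weight above $1/2$. Call these heavy and the others light. No two light vertices are adjacent. Go through the light vertices in turn. If the current one has a pair of neighbours that has not yet been assigned, select that vertex and assign one such pair to it. The assigned pairs are the edges of a minor on the heavy vertices, so by (R2) at most $Ch^2W$ vertices are selected. Again by (R2), the graph induced on the heavy and selected vertices has a tree decomposition with bags of size at most $Ch^3\sqrt W$.

Add to each bag the pairs assigned to its selected vertices. This at most triples the bags and preserves the decomposition, since a selected vertex is adjacent to both members of its pair. Any two neighbours of an unselected light vertex now share a bag. By the Helly property of subtrees, all its neighbours share a bag, so the vertex and its neighbours can be attached as a new leaf bag. Thus $H_1$ has a tree decomposition with bags of size at most $\kappa\sqrt W$. As in any tree decomposition, removing a suitable bag leaves components of weight at most $W/2$. Each vertex of $H_1$ has weight at most $1$, so undoing the contractions gives the required set.

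Now put $r=(16\kappa/\epsilon)^2$ and start with the single piece $V(H)$. Given a piece of weight $W>r$, take the above separator in the graph that it induces. Group the components into two sides of weight at most $2W/3$, and replace the piece by the two sides, each together with the separator. The new pieces have weight at most $3W/4$.

Say that a piece has class $j\ge0$ if its weight lies in $((4/3)^jr,(4/3)^{j+1}r]$, and split the classes in decreasing order. Splitting class $j$ multiplies the summed weight of all pieces by at most $1+\kappa r^{-1/2}(3/4)^{j/2}$. The product of these factors is at most $e^{8\kappa/\sqrt r}\le1+\epsilon$. The total increase equals the summed weight of the separators, so their union $B$ has weight at most $\epsilon\,\omega(V(H))$. A connected set that avoids $B$ stays in one piece, together with its neighbours, at every split. The final pieces have weight at most $r$.
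\end{proof}

\begin{lemma}\label{lem:list}
Let $H$ have no $K_{h+1}$ minor, and let $\Gamma$ be a random set of at most $k$ vertices, $k\ge1$. There are non-random ranks $\rk(u)\in\mathbb Z\cup\{-\infty\}$ and sets $S(u)$ of at most $Ch^6k^4$ vertices such that the following holds with probability at least $0.99$. Whenever a path in $\Gamma$ goes from $u$ to $v$, with $\rk(v)\ge\rk(u)$ and with all vertices before the last of rank at most $\rk(u)$, we have $v\in S(u)$. Paths may repeat vertices or have length zero.
\end{lemma}

\begin{proof}
Let $q(x)=\pr(x\in\Gamma)$ and $V_j=\{x:2^{-j-1}<q(x)\le2^{-j}\}$ for $j\ge0$. Give rank $-j$ to the vertices of $V_j$, and rank $-\infty$ to those with $q(x)=0$. Define weights in $[0,1]$ by
\[
\omega_j(x)=\begin{cases}1,&\rk(x)\ge-j,\\ 2^j\pr(x\in\Gamma,\ \Gamma\cap V_j\ne\emptyset),&\rk(x)<-j.\end{cases}
\]
Since $\sum_xq(x)\le k$ and $\Gamma$ meets at most $k$ of the sets $V_j$,
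\[
\sum_j2^{-j}\omega_j(V(H))\le4k+k^2\le5k^2.
\]
Let $B_j$ be given by Lemma \ref{lem:div} for $\omega_j$ and $\epsilon=1/(500k^2)$. For $u\in V_j\setminus B_j$, let $S(u)$ consist of the vertices of rank at least $-j$ that lie in, or are adjacent to, the component of $u$ in $H-B_j$. Each of them has weight one, so $|S(u)|\le Ch^6k^4$. In all other cases put $S(u)=\emptyset$.

Call $j$ bad if $\Gamma$ meets $V_j$ and contains a vertex of $B_j$ of rank at most $-j$. This has probability at most $2^{-j}\omega_j(B_j)$, so some $j$ is bad with probability at most $5k^2\epsilon=0.01$. Almost surely, all vertices of $\Gamma$ have finite rank. If no $j$ is bad and a path as in the statement starts at $u\in V_j$, then $u$ and all vertices before the last avoid $B_j$. Hence $v\in S(u)$.
\end{proof}

\section{Proof of Theorem \ref{thm:label}}

We first project the walk to a minor in which it occupies few vertices. We then show that its rank has a valley on $[0,T]$ with constant probability, and apply Lemma \ref{lem:list} across the valley.

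\subsection{Projection to a minor}

We bound the displacement in $G$ as in \citet{dlp}, using the embedding of \citet{rao}. Let $\Pi(x)$ be the part of $x$ in the random partition (R1), and let $r_0=R/(2C_0\beta)$. Define
\[
f(x)=\min\{\dist(x,V\setminus\Pi(x)),r_0\}\,e_{\Pi(x)},
\]
where the vectors $e_S$, $S\subset V$, are orthonormal. Regard $f(x)$ as an element of the finite-dimensional Hilbert space of vector-valued functions of the partition, with the mean square norm. Then $f$ is $\sqrt2$-Lipschitz. If $\dist(x,y)>R$, then $\Pi(x)\ne\Pi(y)$ always, and so $\|f(x)-f(y)\|_2^2\ge r_0^2/2$. As $R^2\ge n\tau$, Lemma \ref{lem:move} gives
\[
\pr\{\dist(X_0,X_\tau)>R\}\le Ce^{-cn/\beta^2}.
\]
Take $n=\lceil C\beta^4\rceil$ with $C$ large. Then, with probability at least $0.995$, we have $\dist(X_{j\tau},X_{(j+1)\tau})\le R$ for all $-n\le j<2n$.

Take the partition independent of the walk, and call the connected components of its parts clusters. Contracting them gives a minor $H$ of $G$. Fix a shortest path for each unordered pair $x,y$, and let $\Gamma(x,y)$ be the set of clusters that it meets. For $b\in\mathbb Z$, put
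\[
\Gamma_b=\bigcup_{j=bn}^{(b+1)n-1}\Gamma(X_{j\tau},X_{(j+1)\tau}).
\]
This set is connected in $H$. It is a function of the path on $[bT,(b+1)T]$ that is unchanged when that path is reversed.

An edge joins different parts with probability at most $C_0\beta/R$. So, given a path for which the above $3n$ distances are at most $R$, the set $\Gamma_{-1}\cup\Gamma_0\cup\Gamma_1$ has expected size at most $1+3nC_0\beta$. Let $k=\lceil200(1+3nC_0\beta)\rceil$, and let $\Omega_0$ be the event that these distances are at most $R$ and this set has size at most $k$. By Markov's inequality and averaging, we can fix a partition for which $\pr(\Omega_0)\ge0.99$.

Apply Lemma \ref{lem:list} to the random set equal to $\Gamma_{-1}\cup\Gamma_0\cup\Gamma_1$ on $\Omega_0$ and empty otherwise. Let $\Omega_1$ be the event in its conclusion.

\subsection{Probability of a valley}

Let $M_b$ be the largest rank in $\Gamma_b$. Reversibility gives $\pr(M_1\ge M_0)\ge1/2$. Given $X_0$, the pairs $(M_0,M_1)$ and $(M_{-1},M_{-2})$ are independent and identically distributed. By Jensen's inequality,
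\[
\pr(M_{-2}\ge M_{-1},\ M_0\le M_1)\ge1/4.
\]
On this event, the smaller of $M_{-1}$ and $M_0$ is at most both of its neighbours in the sequence. By stationarity, $\pr(M_0\le\min\{M_{-1},M_1\})\ge1/8$. The reversal $t\mapsto T-t$ exchanges $M_{-1}$ and $M_1$, so
\begin{equation}\label{eq:valley}
\pr(M_0\le M_{-1}\le M_1)\ge1/16.
\end{equation}

\subsection{The lists}

Fix a representative vertex in each cluster. Let $u$ be an element of $\Gamma_{-1}$ of largest rank, chosen by a fixed rule, and let $A$ consist of the representatives of $S(u)$. Let $A_t$ consist of the representatives of $\Gamma(X_t,X_{t+\tau})$ if $\dist(X_t,X_{t+\tau})\le R$ and this set has at most $k$ elements. Otherwise let $A_t$ be empty. Then (i) and (ii) hold, and we may take $N\le Ch^6k^4\le Ch^7$.

Suppose that $\Omega_0$, $\Omega_1$ and the event in \eqref{eq:valley} all occur. This has probability at least $1/16-0.02>1/32$. Go from $u$ to the cluster of $X_T$ within $\Gamma_{-1}\cup\Gamma_0$, where all ranks are at most $\rk(u)$. From there, go within $\Gamma_1$ towards a vertex of rank $M_1$, stopping at the first $v\in\Gamma_1$ on this second leg with $\rk(v)\ge\rk(u)$. Lemma \ref{lem:list} gives $v\in S(u)$, so the representative of $v$ lies in $A\cap\bigcup_tA_t$. \qed

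\section{Auxiliary results for Theorem \ref{thm:main}}

In this section $\mathcal F_0\subset\dots\subset\mathcal F_L$ is any filtration of a finite probability space, and $d_jW=E(W\mid\mathcal F_{j+1})-E(W\mid\mathcal F_j)$. Lemma \ref{lem:mart} controls gradients, and Lemma \ref{lem:kernel} replaces Lemma \ref{lem:move} when $p<2$. The entropy bound in Lemma \ref{lem:mart}(i) is standard, see \citet{bdky} for a related use.

\begin{lemma}\label{lem:mart}
Let $\Lambda$ take at most $J\ge2$ values on each atom of $\mathcal F_0$. Let $\mu_j$ be its conditional law given $\mathcal F_j$, and let $\delta_j=\|\mu_{j+1}-\mu_j\|_1$.
\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item $\sum_jE\delta_j^2\le2\log J$.
\item If $W\in\ell_p^d$ is $\sigma(\mathcal F_0,\Lambda)$-measurable and $\|W\|\le1$, then $\sum_jE\|d_jW\|^2\le C(\log J)^{2\alpha_2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Pinsker's inequality, $\delta_j^2/2$ is at most the relative entropy of $\mu_{j+1}$ with respect to $\mu_j$. The mean of the latter is the expected entropy of $\mu_j$ minus that of $\mu_{j+1}$. Summing gives (i).

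For $p\le2$, (ii) follows from (R4). For $p>2$, consider the linear map $w\mapsto(d_jw/\delta_j)_j$ on scalar $\sigma(\mathcal F_0,\Lambda)$-measurable functions, with $0/0=0$. Give the $j$th component the measure $\delta_j^2\,d\pr$. The map is a contraction on $L_2$ by orthogonality, and on $L_\infty$ by the definition of $\delta_j$. By the Riesz--Thorin theorem it is a contraction on $L_p$. Summing over the coordinates of $W$ gives $\sum_jE\{(\|d_jW\|/\delta_j)^p\delta_j^2\}\le1$. H\"older's inequality now gives
\[
\sum_jE\|d_jW\|^2\le\Big(\sum_jE\delta_j^2\Big)^{1-2/p},
\]
and (i) completes the proof.
\end{proof}

\begin{lemma}\label{lem:kernel}
Let $1<p<2$ and $g(a)=\exp(-\|a\|^p)$. Let $(\xi_j)$ be an adapted process in $\ell_p^d$ with $\|\xi_{j+1}-\xi_j\|\le\epsilon$. For $i=1,\dots,J$, let $t_i\in\{0,\dots,L\}$ be non-random and let $a_i\in\ell_p^d$ be $\mathcal F_{t_i}$-measurable. Put
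\[
D_j^i=1_{\{t_i\le j\}}\{g(\xi_{j+1}-a_i)-g(\xi_j-a_i)\},\qquad
M_t^i=\sum_{j<t}\{D_j^i-E(D_j^i\mid\mathcal F_j)\}.
\]
Then
\[
\pr\Big(\max_{i,\,t\le L}|M_t^i|\ge0.1\Big)\le C\epsilon\sqrt L\,(\log2J)^{\alpha_1}.
\]
\end{lemma}

\begin{proof}
By (R5), $g(a-b)=\langle\Psi(a),\Psi(b)\rangle$ for unit vectors $\Psi(a)$ in a Hilbert space. These satisfy $\|\Psi(a)-\Psi(b)\|_2^2\le2\|a-b\|^p$.

We have $\nabla g(a)=-p\,g(a)\phi(a)$, where $\phi(a)=|a|^{p-1}\operatorname{sign}(a)$ coordinatewise. In the dual norm, $\phi(a)$ has norm $\|a\|^{p-1}$ and $\phi(a)-\phi(b)$ has norm at most $2\|a-b\|^{p-1}$. Hence $\nabla g$ is bounded and $(p-1)$-H\"older, with constants independent of $d$. For $\psi=\sum_ic_ig(\cdot-a_i)$, compare a directional derivative with the difference quotient of step $r>0$. This gives
\begin{equation}\label{eq:landau}
\operatorname{Lip}(\psi)\le\sqrt2\,r^{p/2-1}\Big\|\sum_ic_i\Psi(a_i)\Big\|_2+Cr^{p-1}\sum_i|c_i|.
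\end{equation}

Choose a random index $I$ and sign $\zeta$ with $\zeta M_L^I=\max_i|M_L^i|$, and put $\sigma_i=\zeta1_{\{I=i\}}$. Then
\begin{equation}\label{eq:max}
E\max_i|M_L^i|=\sum_jE\sum_i(d_j\sigma_i)D_j^i.
\end{equation}
We bound the $j$th term by \eqref{eq:landau} with $c_i=1_{\{t_i\le j\}}d_j\sigma_i$. Here $\sum_i|c_i|\le\delta_j$, where $\delta_j$ is as in Lemma \ref{lem:mart} for $\Lambda=(I,\zeta)$. Since $a_i$ is $\mathcal F_j$-measurable when $t_i\le j$, we also have
\[
\sum_ic_i\Psi(a_i)=d_j(1_{\{t_I\le j\}}Y)=:\eta_j,\qquad Y=\zeta\Psi(a_I).
\]
Each $d_j$ is an orthogonal projection and $Y$ is a unit vector. So Doob's inequality gives
\[
\sum_jE\|\eta_j\|_2^2=E\Big\langle Y,\sum_{j\ge t_I}\eta_j\Big\rangle\le2E\max_t\Big\|\sum_{j<t}\eta_j\Big\|_2\le4\Big(\sum_jE\|\eta_j\|_2^2\Big)^{1/2},
\]
and hence $\sum_jE\|\eta_j\|_2^2\le16$. By the Cauchy--Schwarz inequality, \eqref{eq:max} is at most
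\[
C\epsilon\sqrt L\,\{r^{p/2-1}+r^{p-1}(\log2J)^{1/2}\}.
\]
Take $r=(\log2J)^{-1/p}$, and apply the weak maximal inequality to the submartingale $\max_i|M_t^i|$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Sections \ref{sec:near}--\ref{sec:point} prove Proposition \ref{prop:scale}, and the last two subsections prove the theorem.

For the proposition we may assume that $G$ is connected, by treating its components separately. We may also assume that $R$ is as large as we wish. Indeed, one can replace each edge by a path of $l$ edges, extend $lF$ affinely along these paths and replace $R$ by $lR$. Subdivision creates no $K_{h+1}$ minor, and dividing the resulting map by $l$ gives the conclusion for $G$. So, with $n$ as in Theorem \ref{thm:label}, fix a positive multiple $T$ of $n$ such that
\begin{equation}\label{eq:T}
\tfrac12R^2\beta^{-2\alpha_1}\le T\le R^2\beta^{-2\alpha_1}.
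\end{equation}
In particular $1\le T\le R^2$.

\subsection{The label stays close in $\ell_p$}\label{sec:near}

Take any random walk on $G$, and the sets $A,A_t$ of Theorem \ref{thm:label}. We claim that, for a constant $C_1$, with probability at least $1/64$ there is a vertex $v\in A\cap\bigcup_tA_t$ such that
\begin{equation}\label{eq:near}
\|F(X_s)-F(v)\|\le C_1R\qquad\text{for all }0\le s\le T.
\end{equation}
For $p\ge2$, Lemma \ref{lem:move} shows that $F(X_0),\dots,F(X_{2T})$ have diameter at most $CR$, except with probability $1/64$. The claim then follows from Theorem \ref{thm:label}(ii)--(iii).

For $p<2$, put $g_v(x)=g(\{F(x)-F(v)\}/(C_1R))$. Apply Lemma \ref{lem:kernel} twice to the process $F(X_s)/(C_1R)$ on $[0,2T]$, with the points $F(v)/(C_1R)$ as the $a_i$, padding each list to exactly $N$ entries. In the first application, time runs forwards with the filtration $(\mathcal F_s)$, and the vertices of $A$ start at time $0$. In the second, time runs backwards with $(\mathcal G_s)$, and the vertices of $A_t$ start at time $t$. In both, $J\le N^2$. By \eqref{eq:T}, each exceptional event has probability at most $C\sqrt T\beta^{\alpha_1}/(C_1R)\le C/C_1$. This is at most $1/128$ if $C_1$ is large.

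Outside these events, let $v\in A\cap A_t$ and $0\le s\le T$. For $f=g_v$, the two sums in \eqref{eq:lz} are at most $0.2$ and $0.1$ in absolute value. If $C_1$ is large, then $|g_v-Pg_v|\le0.1$ because $\nabla g$ is bounded, and $g_v(X_t)\ge0.9$ because $\dist(v,X_t)\le2R$. Therefore $g_v(X_s)\ge0.9-0.15-0.1>e^{-1}$, which gives \eqref{eq:near}.

\subsection{Averaging the label}

Let $\Lambda$ be the first vertex $v$ as in the claim, in some fixed order, and let $\Lambda=*$ if there is none. Put $\chi=1_{\{\Lambda\ne*\}}$. Given $\mathcal F_0$, and also given $\mathcal G_T$, the label $\Lambda$ takes at most $N^2+1$ values.

For each vertex $v$ fix $z_v\in Z$ with $\|z_v-F(v)\|\le R$, and set $z_*=0$, $z=z_\Lambda$ and $\rho=(C_1+1)R$. On $\{\chi=1\}$ we have $\|z-F(X_s)\|\le\rho$ for $0\le s\le T$. For these $s$, define
\[
m_s(x)=E(\chi\mid X_s=x),\qquad U_s(x)=E(\chi z\mid X_s=x)-m_s(x)F(x),
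\]
both taken to be zero at vertices of stationary probability zero. Let $m$ and $U$ be their averages over $s=0,\dots,T-1$. At every vertex,
\begin{equation}\label{eq:adm}
0\le m\le1,\qquad\|U\|\le\rho,\qquad U+mF\in Z.
\end{equation}
Put $Q(x,y)=\|U(x)-U(y)\|^2+R^2|m(x)-m(y)|^2$. We show that
\begin{equation}\label{eq:avg}
E\,m(X_0)\ge1/64,\qquad E\,Q(X_0,X_1)\le C_2\beta^{2\alpha}.
\end{equation}
The first inequality holds because $E\,m(X_0)=E\chi$.

For the second, let $0\le s<T$ and apply \eqref{eq:two} to $\chi z$ and to $\chi$. This gives
\begin{multline*}
U_{s+1}(X_{s+1})-U_s(X_s)\\
=E(D_s-D'_s\mid X_s,X_{s+1})-m_{s+1}(X_{s+1})\{F(X_{s+1})-F(X_s)\},
\end{multline*}
where the last term has norm at most $1$, and
\begin{align*}
D_s&=d_s\big(\chi\{z-F(X_0)\}\big)+\{F(X_0)-F(X_s)\}\,d_s\chi,\\
D'_s&=d'_s\big(\chi\{z-F(X_T)\}\big)+\{F(X_T)-F(X_s)\}\,d'_s\chi.
\end{align*}
The event $\|F(X_0)-F(X_s)\|>2\rho$ belongs to $\mathcal F_s$ and forces $\chi=0$, so $d_s\chi=0$ on it. Likewise $d'_s\chi=0$ when $\|F(X_T)-F(X_{s+1})\|>2\rho$. The second terms in $D_s$ and $D'_s$ therefore have norms at most $2\rho|d_s\chi|$ and $(2\rho+1)|d'_s\chi|$. Each of $\sum_sE|d_s\chi|^2$ and $\sum_sE|d'_s\chi|^2$ is at most $1$.

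The first terms are bounded by Lemma \ref{lem:mart}(ii), applied to the filtrations $\mathcal F_0\subset\dots\subset\mathcal F_T$ and $\mathcal G_T\subset\dots\subset\mathcal G_0$. Using stationarity and $T\le R^2$, we obtain
\[
\sum_{s=0}^{T-1}E\|U_{s+1}(X_1)-U_s(X_0)\|^2\le CR^2\beta^{2\alpha_2}.
\]
Moreover,
\[
T\{U(X_1)-U(X_0)\}=\sum_{s=0}^{T-1}\{U_{s+1}(X_1)-U_s(X_0)\}+U_0(X_1)-U_T(X_1).
\]
Since $\|U_0\|,\|U_T\|\le\rho$, the Cauchy--Schwarz inequality gives $E\|U(X_1)-U(X_0)\|^2\le CR^2\beta^{2\alpha_2}/T$. The same computation for $\chi$ alone gives $E|m(X_1)-m(X_0)|^2\le C/T$. With \eqref{eq:T}, this proves \eqref{eq:avg}.

\subsection{From averages to pointwise bounds}\label{sec:point}

The pairs $(m,U)$ satisfying \eqref{eq:adm} form a compact convex set $\mathcal C$ that does not depend on the walk. On $\mathcal C$, consider the continuous convex functions
\[
\varphi_x=\frac1{128}-m(x)\quad(x\in V),\qquad
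\varphi_{xy}=\frac{Q(x,y)}{128\,C_2\beta^{2\alpha}}-2\quad(xy\in\mathcal E).
\]
Suppose that they are nowhere all non-positive. By the minimax theorem, there are $\kappa_x,c_{xy}\ge0$ such that $\sum\kappa_x\varphi_x+\sum c_{xy}\varphi_{xy}>0$ throughout $\mathcal C$. Normalize them so that $\pi_x=\kappa_x+\sum_yc_{xy}$ sums to one over $x$.

On the support of $\pi$, the probabilities $P(x,y)=c_{xy}/\pi_x$ and $P(x,x)=\kappa_x/\pi_x$ define a random walk with stationary law $\pi$. Its pair from \eqref{eq:avg} satisfies
\[
\sum_x\kappa_x\varphi_x\le\frac1{128}-\frac1{64}+2\sum_{xy\in\mathcal E}c_{xy},\qquad
\sum_{xy\in\mathcal E}c_{xy}\varphi_{xy}\le\frac1{128}-2\sum_{xy\in\mathcal E}c_{xy}.
\]
Adding these gives a contradiction.

So some pair in $\mathcal C$ has $m\ge1/128$ at every vertex and $Q\le C\beta^{2\alpha}$ on every edge. The map $F_R=F+U/m$ takes values in $Z$, lies within $128\rho$ of $F$, and is $C\beta^\alpha$-Lipschitz. This proves Proposition \ref{prop:scale}.

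\subsection{Part (i). Upper bound}

We verify the condition in Lemma \ref{lem:dual}. First let $F$ be $1$-Lipschitz, and put $Z=\operatorname{span}F(K)$ and $D(x)=\dist(x,K)$. Let $r_0=0$ and $r_j=2^{j-1}$ for $j\ge1$. For $j\ge1$, apply Proposition \ref{prop:scale} with $R=r_{j+1}$ to the graph induced on $\{D\le r_{j+1}\}$, and call the result $F_j$. Put $F_0=F$. For $r_j\le D(x)\le r_{j+1}$, define
\[
\widetilde F(x)=\{1-\theta(x)\}F_j(x)+\theta(x)F_{j+1}(x),\qquad\theta(x)=\frac{D(x)-r_j}{r_{j+1}-r_j}.
\]
These definitions agree where they overlap, and $\widetilde F=F$ on $K$. Since $D$ is integer-valued, $F_0$ has non-zero weight only on $K$, so $\widetilde F$ takes values in $Z$.

For every edge, the values of $D$ at its ends lie in a common interval $[r_j,r_{j+1}]$. There $\theta$ changes by at most $1/(r_{j+1}-r_j)$, and $\|F_{j+1}-F_j\|\le Cr_{j+2}\le4C(r_{j+1}-r_j)$. Hence $\widetilde F$ is $C\beta^\alpha$-Lipschitz.

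For general $F$, choose rational numbers $\ell_{xy}>\|F(x)-F(y)\|$ with common denominator $l$. Replace each edge $xy$ by a path of $l\ell_{xy}$ edges, and apply the preceding case to the affine extension of $lF$. After dividing by $l$, we obtain an extension whose increments are at most $C\beta^\alpha\ell_{xy}$. Letting $\ell_{xy}\downarrow\|F(x)-F(y)\|$ and passing to a convergent subsequence gives \eqref{eq:edge} with $\lambda=C\beta^\alpha$.

\subsection{Part (ii). Lower bound}

We apply the linearization method of \citet{jl} to the badly complemented subspace of \citet{sob}. Let $\lambda=\lambda_p(G)$, and let $d\ge16$ be a power of $4$ with $d^{11d}\le h(G)$. We show that $\lambda\ge d^\alpha/8$. For large $h$, the largest such $d$ is at least $c\log h/\log\log h$, which gives Part (ii). For bounded $h$ it suffices to note that $\lambda\ge1$. We may assume that $\lambda\le d$.

Let $S$ be the Sylvester--Hadamard matrix of order $d$. It is symmetric, has entries $\pm1$ and trace $0$, and satisfies $S^2=dI$. Put
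\[
Z=\{y:Sy=\sqrt d\,y\},\qquad s_i=Se_i,\qquad z_i=s_i+\sqrt d\,e_i\in Z\cap\mathbb Z^d.
\]
Let $V_0$ be the set of integer points with supremum norm at most $d^{10}$. Since $|V_0|\le d^{11d}\le h(G)$ and $G$ is connected, $V$ can be partitioned into connected, pairwise adjacent sets indexed by $V_0$. Let $F$ map each set to its index, and let $K=F^{-1}(Z)$. By \eqref{eq:edge}, $\widetilde F$ is constant on each set. It therefore defines a map $\Phi:V_0\to Z$ that fixes $V_0\cap Z$ and is $\lambda$-Lipschitz for the norm of $\ell_p^d$.

Let $L=12d^3$ and $\xi=a+\sum_ib_iz_i$, where $a$ is uniform on $\{1,\dots,L\}^d$ and, independently, $b$ is uniform on $\{1,\dots,L^2\}^d$. For integer vectors with $\|y\|_1\le2d$, put
\[
\psi(y)=E\{\Phi(\xi+y)-\Phi(\xi)\},
\]
so that $\|\psi(y)\|\le\lambda\|y\|$. All points used here and below lie in $V_0$. Let $B:\mathbb R^d\to Z$ be the linear map with $Be_i=\psi(e_i)$.

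Translating $\xi$ by an integer vector $y$ changes its law by at most $2\|y\|_1/L$ in $\ell_1$ norm. Writing $y$ as a sum of signed unit vectors, we get
\[
\|\psi(y)-By\|\le2\lambda\|y\|_1^2/L\le2/3.
\]
Also $\|\Phi(a+z)-(a+z)\|\le(\lambda+1)dL$ whenever $z\in V_0\cap Z$ and $a+z\in V_0$. Telescoping the average over $b_i$ gives
\[
\|\psi(z_i)-z_i\|\le2(\lambda+1)d/L\le1/3.
\]
Consequently $\|Bz_i-z_i\|\le1$, $\|Be_i\|\le\lambda$ and $\|Bs_i\|\le\lambda d^{1/p}+1$.

Since $SB=\sqrt d\,B$,
\[
2\tr(BS)=\tr(BS)+\sqrt d\,\tr(B)=\sum_i\langle e_i,Bz_i\rangle\ge d^{3/2}-d.
\]
On the other hand, $\tr(BS)$ equals both $\sum_i\langle e_i,Bs_i\rangle$ and $\sum_i\langle s_i,Be_i\rangle$. These are at most $d(\lambda d^{1/p}+1)$ and $\lambda d^{2-1/p}$, respectively. As $\min\{1/p,1-1/p\}=1/2-\alpha$, we conclude that
\[
\lambda d^{1/2-\alpha}\ge(\sqrt d-3)/2\ge\sqrt d/8.
\]
This completes the proof of Theorem \ref{thm:main}. \qed

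\end{document}
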